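\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage{float}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pp}{\Pi_+}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\ur}{u_{\mathrm{rad}}}
\newcommand{\ut}{u_{\mathrm{tan}}}
\newcommand{\Om}{\boldsymbol\Omega}
\newcommand{\dv}{\operatorname{div}_2}
\newcommand{\jx}{\langle x\rangle}

\title[The Four-Fifths Law with a Fixed Force]
{The Four-Fifths Law for Steady Navier--Stokes Flows in $\R^3$ Driven by a Fixed Force}
\author{Claude}
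\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
We prove that Kolmogorov's zeroth law and four-fifths law hold for a family
of smooth, steady, finite-energy solutions of the Navier--Stokes equations
in $\R^3$.  The force is smooth, compactly supported, and independent of time
and of the viscosity $\nu$.  It may be any axisymmetric swirl-free force with
nonzero anti-parallel curl.  As $\nu\to0$, the dissipation rate
$\varepsilon_\nu$ and the kinetic energy in the forcing region stay between
positive constants, and the space-integrated longitudinal structure function
of third order satisfies
\[
 \left|\frac{S_\nu(\ell)}{\varepsilon_\nu\ell}+\frac45\right|
 \le C\Bigl(\ell^2+\frac{\ell_\nu}{\ell}\Bigr)
 \quad\text{for }\ell_\nu\le\ell\le1,
 \qquad \ell_\nu=\nu^{1/3}[\log(2+\nu^{-1})]^{8/3}.
\]
The exponent $1/3$ is sharp for these solutions.  They decay like
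$|x|^{-2}$, so that this class of forces admits physically reasonable
solutions, in the sense of Finn, at every Reynolds number.  The zeroth law is
also proved for long-time averages of the flow that starts from rest.  The
argument combines the monotone mixed moment of Cao, Fan and Qin with an
estimate for the energy flux through spheres.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

A central problem in the mathematics of turbulence is to explain how a
slightly viscous fluid disposes of the energy that it receives at large
scales.  The motion is governed by the Navier--Stokes equations
\begin{equation}\label{eq:NS}
 \partial_tu+(u\cdot\nabla)u+\nabla p=\nu\Delta u+f,\qquad\nabla\cdot u=0 .
\end{equation}
Kolmogorov's theory \cite{K41,Frisch} makes two predictions about stationary
regimes in which a force $f$ of unit size and unit length scale is kept fixed
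while $\nu\to0$.  According to the \emph{zeroth law}, the velocity at the
forcing scale and the dissipation rate
\begin{equation}\label{eq:eps}
 \varepsilon:=\nu\int|\nabla u|^2\dd x
\end{equation}
both remain of order one.  According to the \emph{four-fifths law}, the
structure function
\begin{equation}\label{eq:S}
 S(\ell):=\frac1{4\pi}\int_{\mathbb S^2}\int
 \bigl([u(x+\ell n)-u(x)]\cdot n\bigr)^3\dd x\dd n
\end{equation}
is asymptotic to $-\frac45\varepsilon\ell$ in an inertial range
$\ell_\nu\ll\ell\ll1$, where $\ell_\nu\to0$.  For unsteady or random flows,
\eqref{eq:eps} and \eqref{eq:S} are averaged.  The second law says that the
nonlinearity carries all of the injected energy through every scale of the
inertial range.  It is a long-standing question whether \eqref{eq:NS} has
any family of stationary regimes, driven by one smooth force, that obeys both
laws.

The known derivations of the four-fifths law are conditional.  Exact
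relations between $S$ and the energy flux were established by Nie--Tanveer
\cite{NT}, Duchon--Robert \cite{DR}, Eyink \cite{Eyink} and Novack
\cite{Novack}; see also \cite{HPZZ}.  Foias--Manley--Rosa--Temam \cite{FMRT}
deduced a cascade from the hypothesis that the Taylor length is small.  For
white-noise forcing on $\mathbb T^3$,
Bedrossian--Coti Zelati--Punshon-Smith--Weber \cite{BCPW} proved the
four-fifths law under the hypothesis $\nu\,\mathbb E\|u\|_{L^2}^2\to0$.
Hypotheses of this kind have been verified for passive scalars \cite{BBPS}.
For the velocity, the general estimates, such as those of Doering--Foias
\cite{DF}, bound the dissipation at large Reynolds number only from above.

Lower bounds have come from constructions.  Bru\`e--De Lellis \cite{BD}
obtained anomalous dissipation on a finite time interval, and
Johansson--Sorella \cite{JS} did so with forces that do not depend on time.
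Cheskidov \cite{Cheskidov} treated long-time averages.  In these works the
force changes with $\nu$ and is controlled only in norms of low regularity.
Table~\ref{tab:history} compares them with the present paper.

\begin{table}[H]
\centering
\caption{Dissipation and cascade for the forced Navier--Stokes equations}
\label{tab:history}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}p{.25\textwidth}p{.07\textwidth}p{.27\textwidth}p{.31\textwidth}@{}}
\toprule
Reference & Domain & Force & Conclusion\\
\midrule
Bedrossian et al.\ \cite{BCPW} & $\mathbb T^3$ & fixed, white in time
 & four-fifths law, conditional\\
Bru\`e--De Lellis \cite{BD} & $\mathbb T^3$ & depends on $\nu$ and $t$
 & anomaly in finite time\\
Johansson--Sorella \cite{JS} & $\mathbb T^3$ & depends on $\nu$
 & anomaly in finite time\\
Cheskidov \cite{Cheskidov} & $\mathbb T^3$ & depends on $\nu$ and $t$
 & anomaly in long-time average\\
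Present work & $\R^3$ & fixed, steady, $C_c^\infty$
 & zeroth and four-fifths laws\\
\bottomrule
\end{tabular}
\end{table}

We answer the question affirmatively in $\R^3$, by means of steady
solutions.  To the best of our knowledge, this is the first unconditional
instance of the two laws for \eqref{eq:NS} with a smooth force that is
independent of $\nu$.  In the whole space the four-fifths law is the
substantial part of the statement.  A round jet, for example, is expected to
carry energy far away and to dissipate it there without creating any small
scales.

The construction also bears on a classical problem about steady flows.  Leray
\cite{Leray} produced steady solutions with finite Dirichlet integral for
data of any size.  When the fluid is at rest at infinity, it is not known in
general whether they satisfy the energy equality, or whether any of them
decays like $|x|^{-1}$; see \cite[Chapter~X]{Galdi}.  Solutions with this
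decay are called physically reasonable, after Finn \cite{Finn}.  Their
existence and asymptotics \cite{Finn,KS}, like the existence of steady
solutions with finite energy \cite{BS,BBIS}, have been obtained under
smallness assumptions.  For large axisymmetric solutions the standard bound
is $|u|\le C(r^{-1}\log r)^{1/2}$, where $r$ is the distance to the axis; see
\cite{CPZ} and, for recent work on decay estimates, \cite{WY}.  For our class
of forces we obtain the decay $|x|^{-2}$ with no restriction on size.

Our main tool comes from the study of colliding vortex rings in an ideal
fluid.  Choi--Jeong \cite{CJ} showed that the vertical moment of
anti-parallel axisymmetric vorticity is monotone.  Cao--Fan--Qin \cite{CFQ}
found a mixed radial--axial moment whose derivative is minus a sum of
squares, and used it to force the conserved energy away from the axis.  In a
forced flow the same moment is produced at a rate that does not depend on the
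solution.  Its balance therefore bounds the local kinetic energy uniformly in
$\nu$.

Three limitations should be stated plainly.  First, the domain is $\R^3$, and
we prove nothing about the torus.  The proof uses the unlimited stretching of
vortex rings, and the total kinetic energy is not claimed to be bounded
uniformly in $\nu$.  Second, the four-fifths law is proved for steady
solutions, whose stability we do not discuss.  For the flow that starts from
rest we prove only the zeroth law.  Third, our solutions are neither
homogeneous nor isotropic, and their dissipation scale is $\nu^{1/3}$, not
Kolmogorov's $\nu^{3/4}$.

\subsection{Setting and main results}

We use cylindrical coordinates $(r,\theta,z)$.  A vector field is called
\emph{symmetric} if it has the form
$v^r(r,z)\mathbf e_r+v^z(r,z)\mathbf e_z$ with $v^r$ even and $v^z$ odd in
$z$.  Throughout the paper, the force is a symmetric field
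$f\in C_c^\infty(B_1;\R^3)$ such that
\begin{equation}\label{eq:force}
 \nabla\times f=-g\,\mathbf e_\theta,\qquad
 g\ge0\ \text{ for }z>0,\qquad g\not\equiv0 .
\end{equation}
An example is the horizontal push $f(x)=\zeta(|x|^2)(x_1,x_2,0)$, where
$\zeta\not\equiv0$ is smooth and non-increasing on $[0,\infty)$ and vanishes
on $[\frac12,\infty)$.  Replacing $f$ by its divergence-free part would change
only the pressure.  For $0<\nu\le1$, put
\[
 L_\nu:=\log(2+\nu^{-1}),\qquad \ell_\nu:=\nu^{1/3}L_\nu^{8/3}.
\]
In the statements below, $c$ and $C$ are positive constants that depend only
on $f$.

\begin{theorem}\label{thm:main}
Let $f$ be as above.  For every $0<\nu\le1$, equation \eqref{eq:NS} has a
smooth, symmetric, steady solution $u_\nu\in H^1(\R^3)\cap L^\infty(\R^3)$
with the following properties.  Its dissipation rate satisfies
\begin{equation}\label{eq:zeroth}
 c\le\varepsilon_\nu=\int_{\R^3}f\cdot u_\nu\dd x\le C,
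\end{equation}
and its local energy satisfies
\begin{equation}\label{eq:local-main}
 c\le\int_{B_R}|u_\nu|^2\dd x\le CR[\log(2+R)]^2\qquad(R\ge1).
\end{equation}
Moreover, its structure function satisfies
\begin{equation}\label{eq:45}
 \left|\frac{S_\nu(\ell)}{\varepsilon_\nu\ell}+\frac45\right|
 \le C\Bigl(\ell^2+\frac{\ell_\nu}{\ell}\Bigr)
 \qquad(\ell_\nu\le\ell\le1).
\end{equation}
\end{theorem}

The next theorem locates the dissipation in space and in frequency.  Its last
assertion shows that the inertial range in \eqref{eq:45} is optimal up to
logarithms.

\begin{theorem}\label{thm:scale}
The solutions of Theorem~\ref{thm:main} satisfy
\begin{align}
 \nu\int_{|x|>R}|\nabla\times u_\nu|^2\dd x
 &\le C\nu^{-1/3}R^{-1}[\log(2+R)]^{10/3}&&(R\ge1),\label{eq:tail}\\
 \nu\int_{\R^3}\min\{|k|^2,\ell^{-2}\}\,|\widehat{u_\nu}(k)|^2\dd k
 &\le C\ell_\nu/\ell&&(\ell_\nu\le\ell\le1),\label{eq:low}\\
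 |S_\nu(\ell)|&\le CL_\nu^{-2/3}\,\ell
 &&(0<\ell\le\nu^{1/3}L_\nu^{-5}).\label{eq:sharp}
\end{align}
\end{theorem}

\begin{theorem}\label{thm:decay}
For each $0<\nu\le1$ there is $C_\nu>0$ such that the solution of
Theorem~\ref{thm:main} satisfies
\[
 |u_\nu(x)|\le C_\nu(1+|x|)^{-2}\qquad(x\in\R^3).
\]
\end{theorem}

Since \eqref{eq:force} is preserved when $f$ is multiplied by a positive
number, scaling gives steady solutions with this decay for every viscosity
and every amplitude of the force.  Our last result concerns the evolution
problem.

\begin{theorem}\label{thm:rest}
Let $0<\nu\le1$, and let $u$ be the global smooth finite-energy solution of
\eqref{eq:NS} with $u(0)=0$.  Then
\[
 c\le\liminf_{T\to\infty}\frac\nu T\int_0^T\|\nabla u\|_{L^2}^2\dd t
 \le\limsup_{T\to\infty}\frac\nu T\int_0^T\|\nabla u\|_{L^2}^2\dd t\le C,
\]
and $T^{-1}\int_0^T\int_{B_R}|u|^2\dd x\dd t\le CR[\log(2+R)]^2$ for all
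$T>0$ and $R\ge1$.
\end{theorem}

\subsection{Mixed moments and proof strategy}

We add a damping term $\alpha u$ to the steady equations, prove estimates
that are uniform in $\alpha$, and then let $\alpha\to0$.  There are five
steps.

\begin{itemize}
\item\textbf{The mixed moment.}
The weight of \cite{CFQ} is
\begin{equation}\label{eq:Phi}
 \Phi(r,z):=\int_0^z\sqrt{r^2+s^2}\dd s .
\end{equation}
It is annihilated by the adjoint of the viscous operator, and viscosity
contributes only an axis term of the good sign.  Together with two auxiliary
weights, it gives the upper bounds in \eqref{eq:zeroth} and
\eqref{eq:local-main}.

\item\textbf{The force must do work.}
The stream function and the vorticity have fixed signs in $\{z>0\}$.  If the
work of the force were small, both would be small in $L^1$ where the force
acts.  The flow could then not remove the vorticity created there.

\item\textbf{Energy flux through spheres.}
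We write the flux as an integral of the velocity against a nonnegative energy
density.  Away from the axis, the velocity on a sphere obeys a
one-dimensional interpolation inequality.  Near the axis, the mixed moment
bounds the circulation, which excludes a round jet.  The result is
\eqref{eq:tail}.

\item\textbf{Decay.}
The dissipation of the mixed moment is integrable, so its contribution from
distant shells tends to zero.  The flux estimate turns this into
$|u_\nu|=o(|x|^{-1})$, and a perturbation argument does the rest.

\item\textbf{The four-fifths law.}
By \eqref{eq:tail}, the dissipation takes place in a ball of radius about
$\nu^{-1/3}$.  By \eqref{eq:local-main}, this ball contains energy at most
about $\nu^{-1/3}$.  Motions of scale $\ell$ in it dissipate at most about
$\nu^{2/3}\ell^{-2}$, which is negligible when $\ell\gg\nu^{1/3}$.
\end{itemize}

\noindent\textbf{Organization of the paper:}
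Section~\ref{sec:prelim} introduces the damped problem and records three
integral relations.  Section~\ref{sec:proof} carries out the five steps.
Appendix~\ref{app:existence} constructs the damped solutions and verifies the
sign and decay properties needed for the integrations by parts.

\section{Preliminaries}\label{sec:prelim}

\subsection{Admissible fields}

Let $\Pp=\{r>0,\ z>0\}$ and $\jx=(1+|x|^2)^{1/2}$.  We use polar coordinates
$r=\varrho\cos\vartheta$, $z=\varrho\sin\vartheta$ in $\Pp$, and write
\[
 \gamma=\frac r\varrho,\qquad\sigma=\frac z\varrho,\qquad
 \ur=\gamma u^r+\sigma u^z,\qquad\ut=-\sigma u^r+\gamma u^z .
\]
Double integrals are taken over $\Pp$, or over the indicated part of it, with
respect to $\mathrm dr\,\mathrm dz$.  Thus $\int_{\R^3}F\dd x=4\pi\iint rF$ if
$F$ is axisymmetric and even in $z$.  We denote the planar divergence by
$\dv$, and set
\[
 \Lcal:=\partial_r^2-r^{-1}\partial_r+\partial_z^2=r\dv(r^{-1}\nabla\,\cdot\,),
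 \qquad\Delta_5:=\partial_r^2+3r^{-1}\partial_r+\partial_z^2 .
\]
The second operator is the Laplacian of $\R^4\times\R$, acting on functions
that are radial in the first variable.

For a symmetric divergence-free field $u$, write
\[
 \Om=\nabla\times u=-w\,\mathbf e_\theta,\qquad
 w=\partial_ru^z-\partial_zu^r,\qquad\xi=w/r .
\]
We call $u$ \emph{admissible} if it is the Biot--Savart velocity of $\Om$,
where $\xi$ is smooth on $\R^3$, $\xi\ge0$ for $z>0$, and
$|\nabla^j\xi|\le C\jx^{-10}$ for $j\le2$.  Such a field lies in $H^2(\R^3)$
and satisfies, with a constant that depends on $u$,
\begin{equation}\label{eq:adm-decay}
 |u|+|\nabla u|\le C\jx^{-2},\qquad|u^r|\le C\min\{r,1\}\jx^{-2}.
\end{equation}
Its stream function $\psi=r^2(-\Delta_5)^{-1}\xi$ vanishes on $\partial\Pp$,
is nonnegative in $\Pp$ by the maximum principle, and satisfies
\begin{equation}\label{eq:psi}
 u^r=\frac{\psi_z}r,\quad u^z=-\frac{\psi_r}r,\quad
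 \ur=\frac{\psi_\vartheta}{r\varrho},\quad\ut=-\frac{\psi_\varrho}r,\quad
 w=-\dv\frac{\nabla\psi}r .
\end{equation}
Integration by parts gives the following formula for the work of the force:
\begin{equation}\label{eq:W}
 W:=\int_{\R^3}f\cdot u\dd x=4\pi\iint\psi g\ \ge0 .
\end{equation}

We treat two problems in parallel, always with $0<\nu\le1$.
\begin{itemize}
\item[(S)] The steady problem
$\alpha u+(u\cdot\nabla)u+\nabla p=\nu\Delta u+f$, $\nabla\cdot u=0$, where
$0<\alpha\le1$.
\item[(E)] The evolution problem \eqref{eq:NS} with $u(0)=0$.  Here we put
$\alpha=0$.
\end{itemize}

\begin{lemma}\label{lem:existence}
Problem \textup{(S)} has an admissible solution.  Problem \textup{(E)} has a
global smooth solution, which is admissible uniformly on bounded time
intervals.
\end{lemma}

The proof is given in Appendix~\ref{app:existence}.  In both cases, with the
smooth function $G:=g/r$,
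\begin{align}
 (\partial_t+\alpha)w+\dv(wu)&=\nu\dv\bigl(r^{-1}\nabla(rw)\bigr)+g,
 \label{eq:w}\\
 (\partial_t+\alpha)\xi+u\cdot\nabla\xi&=\nu\Delta_5\xi+G.\label{eq:xi}
\end{align}
For a quantity $F$ we write $\overline F=F$ in case (S), and
$\overline F=T^{-1}\int_0^TF\dd t$ in case (E).  From now on, $c$ and $C$
depend only on $f$ unless a subscript indicates otherwise.

\subsection{Moments of the vorticity}

The inviscid part of the next lemma is \cite[Lemma~3.1]{CFQ}.  We include the
short computation.

\begin{lemma}\label{lem:multiplier}
Let $\phi\in C^1(\overline{\Pp})$ be nonnegative and smooth for $r>0$.
Suppose that $\phi(r,0)=0$, that $\nabla\phi$ grows at most linearly, that
$\Lcal\phi$ is bounded, and that
\[
 Q_\phi:=\Bigl(\phi_{rz}-\frac{\phi_z}r\Bigr)(u^r)^2-\phi_{rz}(u^z)^2
 +\Bigl(\phi_{zz}-\phi_{rr}+\frac{\phi_r}r\Bigr)u^ru^z
\]
is integrable on $\Pp$.  Then, in cases \textup{(S)} and \textup{(E)},
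\begin{equation}\label{eq:multiplier}
 \Bigl(\frac{\mathrm d}{\mathrm dt}+\alpha\Bigr)\iint\phi w
 +\frac12\int_0^\infty\phi_z(0,z)\,u^z(0,z)^2\dd z-\iint Q_\phi
 \le\iint\phi g+\nu\iint w\,\Lcal\phi .
\end{equation}
The average of the first term on the left is nonnegative.
\end{lemma}

\begin{proof}
Since $\dv u=-u^r/r$, we have
\begin{align*}
 wu^r&=\partial_r(u^ru^z)+\tfrac12\partial_z[(u^z)^2-(u^r)^2]+u^ru^z/r,\\
 wu^z&=\tfrac12\partial_r[(u^z)^2-(u^r)^2]-\partial_z(u^ru^z)-(u^r)^2/r .
\end{align*}
Multiply \eqref{eq:w} by $\phi$ and integrate over
$\Pp\cap\{r>\delta,\ \varrho<R\}$.  Integrate the convective term by parts,
insert these identities, and integrate by parts again.  Treat the viscous
term by Green's formula.  There is no contribution from $z=0$, where $\phi$,
$\phi_r$, $u^z$ and $w$ vanish.  The contribution from $\varrho=R$ tends to
zero by \eqref{eq:adm-decay} and the decay of $\xi$.  As $\delta\to0$ we have
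$u^r\to0$, $w\to0$ and $r^{-1}\partial_r(rw)\to2\xi$ on $r=\delta$.  The
result is \eqref{eq:multiplier} as an equality, with the additional term
$-2\nu\int_0^\infty\phi(0,z)\xi(0,z)\dd z\le0$ on the right.  The last
assertion holds because $\iint\phi w\ge0$, with equality at $t=0$ in case
(E).
\end{proof}

For an interval $I\subset[0,\infty)$, define
\begin{equation}\label{eq:D}
 \Dcal_I:=\iint_{\varrho\in I}\frac{\ut^2}\gamma
 +\frac12\int_Iz\,u^z(0,z)^2\dd z,\qquad\Dcal:=\Dcal_{[0,\infty)} .
\end{equation}
This is the dissipation of the mixed moment.  It is finite by
\eqref{eq:adm-decay}, and it controls weighted circulations.

\begin{lemma}\label{lem:circulation}
Let $u$ be admissible.  If $q\in C^1([0,\infty))$ is bounded, is supported in
$I$, and satisfies $q(0)=0$, then
\[
 \left|\iint\sigma q(\varrho)\,w\right|\le C\,\Dcal_I^{1/2}
 \left(\int_0^\infty\bigl(q^2+\varrho^2q'^2\bigr)\frac{\mathrm d\varrho}\varrho
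 \right)^{1/2}.
\]
\end{lemma}

\begin{proof}
The radial and tangential components of $\nabla(\sigma q)$ are $\sigma q'$
and $\gamma q/\varrho$.  Integration by parts therefore gives
\[
 \iint\sigma qw=\iint\Bigl(\frac{\gamma q}\varrho\,\ur-\sigma q'\ut\Bigr)
 -\int_0^\infty q(z)\,u^z(0,z)\dd z .
\]
By \eqref{eq:psi}, $\gamma\ur=\varrho^{-2}\psi_\vartheta$, and the integral of
this function in $\vartheta$ is zero.  The two remaining terms are estimated
by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The structure function}

We need the following version of the K\'arm\'an--Howarth relation; compare
\cite{NT,Eyink,Novack}.  Let
\[
 K(h):=\frac{15}{8\pi}(1-|h|^2)_+,\qquad K_\ell(h):=\ell^{-3}K(h/\ell).
\]
The kernel $K$ is even and has integral one, and $\Delta K$ is a finite
measure.  Hence, with $\widehat K(k)=\int Ke^{-ik\cdot h}\dd h$,
\begin{equation}\label{eq:Khat}
 |\widehat K(k)|\le C\min\{1,|k|^{-2}\},\qquad
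 |1-\widehat K(k)|\le C\min\{1,|k|^2\}.
\end{equation}

\begin{lemma}\label{lem:KH}
If $u\in H^1(\R^3)\cap L^\infty(\R^3)$ is a steady solution of
\eqref{eq:NS}, then
\begin{equation}\label{eq:KH}
 -\frac{5S(\ell)}{4\ell}=\int(K_\ell*f)\cdot u\dd x
 -\nu\int\nabla u:(K_\ell*\nabla u)\dd x .
\end{equation}
\end{lemma}

\begin{proof}
The tensor $\mathsf B_{ijk}(h):=\int u_i(x)u_j(x)u_k(x+h)\dd x$ is of class
$C^1$.  With summation over repeated indices, incompressibility gives
\[
 \partial_k\mathsf B_{ijk}=0,\qquad
 \partial_j\mathsf B_{jkk}(h)=-\int[(u\cdot\nabla)u](x)\cdot u(x+h)\dd x .
\]
Expand the cube in \eqref{eq:S} and use the symmetry $n\mapsto-n$.  Two
applications of the divergence theorem then yield
\begin{align*}
 S(\ell)&=\frac6{4\pi\ell^4}\int_{|h|=\ell}\mathsf B_{ijk}h_ih_j\frac{h_k}\ell\dd S
 =\frac3{\pi\ell^4}\int_{B_\ell}\mathsf B_{jkk}h_j\dd h\\
 &=\frac3{2\pi\ell^4}\int_{B_\ell}(\ell^2-|h|^2)\,\partial_j\mathsf B_{jkk}\dd h
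 =-\frac{4\ell}5\int[(u\cdot\nabla)u]\cdot(K_\ell*u)\dd x .
\end{align*}
It remains to test the equation with the divergence-free field
$K_\ell*u\in H^1$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first bound the local energy from above and the work from below.  Both
bounds hold for (S) and for (E).  We then estimate the energy flux for (S),
remove the damping, and deduce the four theorems.

\subsection{The mixed moment and the local energy}

\begin{proposition}\label{prop:local}
In cases \textup{(S)} and \textup{(E)},
\begin{equation}\label{eq:local}
 \overline\Dcal\le C,\qquad
 \overline{\|u\|_{L^2(B_R)}^2}\le CR[\log(2+R)]^2\quad(R\ge1),\qquad
 \overline W\le C .
\end{equation}
In case \textup{(E)} we also have $\iint rz\,w(t)\le Ct$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:multiplier} to three weights.  For each of them,
$|Q_\phi|$ is bounded by a multiple of $\jx^{-3}$ because of
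\eqref{eq:adm-decay}, so it is integrable on $\Pp$.

\smallskip
\noindent\emph{Step 1: The weight $\Phi$.}
From \eqref{eq:Phi},
\[
 \Phi_z=\varrho,\qquad\Phi_r=r\operatorname{arsinh}\frac zr,\qquad
 \Phi_{rz}=\gamma,\qquad\Phi_{zz}=\sigma,\qquad
 \Phi_{rr}-\frac{\Phi_r}r=-\sigma .
\]
Thus $Q_\Phi=-\ut^2/\gamma$, as in \cite{CFQ}, and $\Lcal\Phi=0$.  Inequality
\eqref{eq:multiplier} becomes
\[
 \Bigl(\frac{\mathrm d}{\mathrm dt}+\alpha\Bigr)\iint\Phi w+\Dcal\le\iint\Phi g .
\]
This proves $\overline\Dcal\le C$.  Since $\Phi\ge rz$, it also proves the
last assertion.

\smallskip
\noindent\emph{Step 2: The weight $z$.}
For $\phi=z$, the weight used in \cite{CJ}, we have $Q_\phi=-(u^r)^2/r$ and
$\Lcal\phi=0$.  Hence $\overline{\iint(u^r)^2/r}\le C$.  Since
$\gamma\ur=u^r+\sigma\ut$, we have
$\gamma\ur^2\le4(u^r)^2/r+2\ut^2/\gamma$ for $\varrho\le2$.  Therefore
\begin{equation}\label{eq:inner}
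 \overline{\iint_{\varrho\le2}\gamma\ur^2}\le C .
\end{equation}

\smallskip
\noindent\emph{Step 3: The radial velocity at large distances.}
For $\phi=zh(\varrho)$, direct substitution gives (see also
\cite[Section~3.2]{CFQ})
\begin{gather*}
 Q_\phi=-\Bigl(\frac h\varrho-h'\Bigr)\gamma\ur^2
 -\Bigl(h'+\sigma^2\frac h\varrho\Bigr)\frac{\ut^2}\gamma
 +\sigma\Bigl(\frac{2h}\varrho-\varrho h''\Bigr)\ur\ut,\\
 \Lcal\phi=\sigma q(\varrho),\qquad q:=2h'+\varrho h'' .
\end{gather*}
Let $0<\beta\le\frac12$ and $h=\zeta(\varrho)\varrho^{1-\beta}$, where
$\zeta\ge0$ is a fixed smooth function that vanishes on $[0,1]$ and equals
one on $[2,\infty)$.  For $\varrho\le2$ we have
$|Q_\phi|\le C(\gamma\ur^2+\ut^2/\gamma)$.  For $\varrho\ge2$,
\[
 -Q_\phi\ge\varrho^{-\beta}\bigl(\beta\gamma\ur^2-3|\ur\ut|\bigr)
 \ge\frac\beta2\varrho^{-\beta}\gamma\ur^2-\frac5\beta\,\frac{\ut^2}\gamma .
\]
The axis term in \eqref{eq:multiplier} is at most $C\Dcal$ in absolute value,
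because $|\phi_z(0,z)|\le Cz$.  The function $q$ vanishes on $[0,1]$ and
satisfies $|q|+\varrho|q'|\le C\varrho^{-\beta}$, so
Lemma~\ref{lem:circulation} gives
$|\iint w\Lcal\phi|\le C(\Dcal/\beta)^{1/2}$.  Averaging
\eqref{eq:multiplier} and using \eqref{eq:inner}, we obtain
\[
 \overline{\iint_{\varrho\ge2}\varrho^{-\beta}\gamma\ur^2}\le C\beta^{-2}.
\]
Since $r|u|^2\le\varrho(\gamma\ur^2+\ut^2/\gamma)$, the average of
$\|u\|_{L^2(B_R)}^2$ is at most $CR^{1+\beta}\beta^{-2}$.  We choose
$\beta=1/\log(8+R)$.  Finally, $W\le C\|u\|_{L^2(B_1)}$.
\end{proof}

\subsection{A lower bound for the work}

\begin{proposition}\label{prop:work}
In case \textup{(S)}, $W\ge c$.  In case \textup{(E)},
$\overline W\ge c-C/T$.
\end{proposition}

\begin{proof}
Choose concentric discs $D_1\Subset D_2\Subset D_3\Subset\Pp$ such that
$g\ge c$ on $D_3$.  Since $\psi\ge0$ and $g\ge0$, \eqref{eq:W} gives
$\|\psi\|_{L^1(D_3)}\le CW$.  Test the last equation of \eqref{eq:psi} with a
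nonnegative function in $C_c^\infty(D_3)$ that equals one on $D_2$, and move
both derivatives onto it.  Since $w\ge0$, this gives
$\|w\|_{L^1(D_2)}\le CW$.  The field $\mathbf A=(\psi/r)\mathbf e_\theta$
satisfies $-\Delta\mathbf A=w\mathbf e_\theta$ and
$u=-\nabla\times\mathbf A$.  The interior $W^{1,1}$ estimate for Poisson's
equation with $L^1$ data now yields
\begin{equation}\label{eq:L1}
 \|u\|_{L^1(D_1)}+\|\xi\|_{L^1(D_1)}\le CW .
\end{equation}

Put $\eta=\xi/(1+\xi)$, so that $0\le\eta\le\min\{1,\xi\}$ in $\Pp$.  This
function of $\xi$ is concave, and its derivative lies between $1-2\xi$ and
$1$.  Hence \eqref{eq:xi} implies
\[
 \partial_t\eta+u\cdot\nabla\eta-\nu\Delta_5\eta\ge G-C\xi\qquad\text{in }\Pp .
\]
Multiply by $r\zeta$, where $0\le\zeta\in C_c^\infty(D_1)$ and
$\zeta\not\equiv0$, and integrate by parts.  We use $\dv(ru)=0$ and
$\eta\le1$ in the transport term, and $\eta\le\xi$ in the viscous term.
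Together with \eqref{eq:L1}, this gives
\[
 0<\iint\zeta g\le\frac{\mathrm d}{\mathrm dt}\iint r\zeta\eta+CW .
\]
Since $0\le\iint r\zeta\eta\le C$, averaging completes the proof.
\end{proof}

\subsection{From local energy to the location of the dissipation}

In this subsection $u$ is an admissible solution of (S).  Define
\begin{equation}\label{eq:Z}
 Z(R):=\iint_{\varrho>R}\bigl(\nu rw^2+\alpha\psi w\bigr),\qquad
 X(R):=\frac{RZ(R)}\nu .
\end{equation}
The integrand is nonnegative, so $Z$ is non-increasing.  The energy identity
for (S) reads
\begin{equation}\label{eq:energy}
 4\pi Z(0)=\nu\|\nabla u\|_{L^2}^2+\alpha\|u\|_{L^2}^2=W .
\end{equation}
We measure the size of the flow at distance $R$ by
\begin{equation}\label{eq:Lambda}
 \Lambda(R):=\frac1R\iint_{R/2<\varrho<4R}r|u|^2+\Dcal_{[R/2,4R]} .
\end{equation}

\begin{proposition}\label{prop:flux}
For every $R\ge1$,
\begin{equation}\label{eq:recursion}
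 X(3R)\le\tfrac12X(R/2)+C\bigl[\nu^{-4/3}\Lambda(R)^{5/3}+\Lambda(R)\bigr].
\end{equation}
\end{proposition}

\begin{proof}
Let $C_\varrho\subset\Pp$ be the quarter circle of radius $\varrho$, with
arclength $\mathrm dl=\varrho\dd\vartheta$.  We use four nonnegative functions
of $\varrho$:
\begin{align*}
 a&:=\int_{C_\varrho}r|u|^2\dd l,&
 b&:=\int_{C_\varrho}r\bigl(|\nabla u|^2+\varrho^{-2}|u|^2\bigr)\dd l,\\
 e&:=\int_{C_\varrho}\psi w\dd l,&
 \Gamma&:=\int_{C_\varrho}zw\dd l .
\end{align*}
Here $\nabla u$ is the full three-dimensional gradient.  Fix any number
$\Lambda>\Lambda(R)$, and put
\[
 m:=\Lambda+a+e,\qquad Y:=R\int_R^{3R}b\dd\varrho .
\]

\smallskip
\noindent\emph{Step 1: Pointwise bounds on a circle.}
We claim that, on $C_\varrho$,
\begin{equation}\label{eq:pointwise}
 \psi\le2r\,a^{1/2},\qquad|u|\le Cr^{-1/2}(ab)^{1/4}.
\end{equation}
Let $P\in C_\varrho$.  The arc from the axis to $P$ has length at most
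$\frac\pi2r(P)$, and $r\le r(P)$ on it.  Integrating $|\nabla\psi|=r|u|$ along
this arc and applying the Cauchy--Schwarz inequality gives the first bound.
For the second, choose $P'\in C_\varrho$ with $r(P')\ge\varrho/2$ and
$\varrho^2|u(P')|^2\le Ca$.  On the arc from $P$ to $P'$ we have
$r\ge r(P)/2$.  Hence
\[
 r(P)|u(P)|^2\le\frac{Ca}\varrho+4\int_{C_\varrho}r|u||\nabla u|\dd l
 \le C(ab)^{1/2}.
\]

\smallskip
\noindent\emph{Step 2: Averages in $\varrho$.}
We next show that
\begin{equation}\label{eq:averages}
 \int_R^{3R}m\dd\varrho\le CR\Lambda,\qquad
 \int_R^{3R}\Gamma\dd\varrho\le CR\Lambda^{1/2},\qquad
 Y\le C\bigl[X(R/2)+\Lambda\bigr].
\end{equation}
Let $\chi(\varrho)\ge0$ be a cutoff at scale $R$ that equals one on $[R,3R]$
and is supported in $(R/2,4R)$.  By \eqref{eq:psi},
\begin{equation}\label{eq:local-parts}
 \iint\chi\psi w=\iint\chi r|u|^2-\iint\chi'\psi\,\ut .
\end{equation}
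By \eqref{eq:pointwise}, $\int_{C_\varrho}\psi|u|\dd l\le C\varrho a$.  The
right side of \eqref{eq:local-parts} is thus at most $CR\Lambda$, and the
first estimate follows because $\psi w\ge0$.  The second is
Lemma~\ref{lem:circulation} with $q=\chi$, combined with $w\ge0$.  The third
follows by applying
\begin{equation}\label{eq:divcurl}
 \|\nabla v\|_{L^2}^2=\|\nabla\times v\|_{L^2}^2+\|\nabla\cdot v\|_{L^2}^2
\end{equation}
to $v=\chi u$.

\smallskip
\noindent\emph{Step 3: The flux through $C_\varrho$.}
Outside the unit ball, $g=0$.  Multiplying \eqref{eq:w} by $\psi$ and using
$u\cdot\nabla\psi=0$, we find there
\[
 \nu rw^2+\alpha\psi w
 =\dv\Bigl(-\psi wu+\nu\frac\psi r\nabla(rw)-\nu w\nabla\psi\Bigr).
\]
We integrate over the exterior of $C_\varrho$; there is no contribution from
$\partial\Pp$ or from infinity.  Since
$e=\int_0^{\pi/2}\psi\,(rw)\dd\vartheta/\cos\vartheta$, we have
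$e'=\int_{C_\varrho}[w\psi_\varrho+r^{-1}\psi\,\partial_\varrho(rw)]\dd l$.
Therefore
\begin{equation}\label{eq:flux-identity}
 Z+\nu e'=\int_{C_\varrho}\ur\,\psi w\dd l+2\nu\int_{C_\varrho}w\psi_\varrho\dd l
 \qquad(\varrho\ge1).
\end{equation}
The last term is at most $C\nu(ab)^{1/2}$.  Differentiating $a$ also gives
$a'\le4(ab)^{1/2}$.  To estimate the first term on the right of
\eqref{eq:flux-identity}, we use $\varrho\le r+z$ and \eqref{eq:pointwise} to
get
\[
 \varrho\int_{C_\varrho}\frac{\psi w}r\dd l\le e+2a^{1/2}\Gamma .
\]
Hence, by \eqref{eq:pointwise} and the Cauchy--Schwarz inequality,
\begin{align*}
 \int_{C_\varrho}|u|\psi w\dd l
 &\le C(ab)^{1/4}e^{1/2}\left(\int_{C_\varrho}\frac{\psi w}r\dd l\right)^{1/2}\\
 &\le C\varrho^{-1/2}b^{1/4}\,m\,\bigl(m^{1/4}+\Gamma^{1/2}\bigr).
\end{align*}
Add $\nu a'$ to both sides of \eqref{eq:flux-identity} and divide by $m$.
Since $a^{1/2}/m\le\Lambda^{-1/2}$, we arrive at
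\begin{equation}\label{eq:log-ineq}
 \frac Zm+\nu(\log m)'
 \le C\varrho^{-1/2}b^{1/4}\bigl(m^{1/4}+\Gamma^{1/2}\bigr)
 +C\nu\Lambda^{-1/2}b^{1/2}.
\end{equation}

\smallskip
\noindent\emph{Step 4: Integration.}
By \eqref{eq:averages}, there is $R_1\in[R,2R]$ with $m(R_1)\le C\Lambda$.
Moreover $m(3R)\ge\Lambda$, and
\[
 \int_{R_1}^{3R}\frac{\mathrm d\varrho}m
 \ge R^2\left(\int_R^{3R}m\dd\varrho\right)^{-1}\ge\frac{cR}\Lambda .
\]
We integrate \eqref{eq:log-ineq} over $[R_1,3R]$.  H\"older's inequality and
\eqref{eq:averages} give
\[
 \frac{RZ(3R)}\Lambda\le C\nu+C\Lambda^{1/4}Y^{1/4}+C\nu\Lambda^{-1/2}Y^{1/2}.
\]
By Young's inequality, for every $0<\delta<1$,
\[
 X(3R)\le C\bigl(\Lambda+\nu^{-1}\Lambda^{5/4}Y^{1/4}+\Lambda^{1/2}Y^{1/2}\bigr)
 \le\delta Y+C_\delta\bigl(\nu^{-4/3}\Lambda^{5/3}+\Lambda\bigr).
\]
We insert the bound for $Y$ from \eqref{eq:averages}, fix $\delta$ small, and
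let $\Lambda\downarrow\Lambda(R)$.
\end{proof}

\begin{proposition}\label{prop:tail}
In case \textup{(S)},
\begin{equation}\label{eq:Ztail}
 Z(R)\le C\nu^{-1/3}R^{-1}[\log(2+R)]^{10/3}\quad(R\ge1),\qquad
 \nu\|\nabla\xi\|_{L^2(\R^3)}^2\le C .
\end{equation}
\end{proposition}

\begin{proof}
Proposition~\ref{prop:local} gives $\Lambda(R)\le C[\log(2+R)]^2$.  Hence
\eqref{eq:recursion} implies
\[
 X(s)\le\tfrac12X(s/6)+C\nu^{-4/3}[\log(2+s)]^{10/3}\qquad(s\ge3).
\]
For $s\le3$ we have $X(s)\le C/\nu$ by \eqref{eq:energy}.  Induction over the
intervals $(3\cdot6^{j-1},3\cdot6^j]$ yields
$X(s)\le C\nu^{-4/3}[\log(2+s)]^{10/3}$, which is the first estimate.

For the second, multiply \eqref{eq:xi} by $\xi$ and integrate over $\R^3$.
Here $\Delta_5=\Delta+2r^{-1}\partial_r$, and the last term contributes
$-2\pi\nu\int_\R\xi(0,z)^2\dd z\le0$.  Since $G$ is smooth, odd in $z$ and
supported in $B_1$,
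\[
 \nu\|\nabla\xi\|_{L^2}^2\le4\pi\iint Gw\le C\iint_{\varrho<1}zw
 \le C\Dcal^{1/2}\le C .
\]
The third inequality is Lemma~\ref{lem:circulation} with $q\ge0$ compactly
supported and equal to $\varrho$ on $[0,1]$.
\end{proof}

\subsection{Removal of the damping and decay at infinity}

We use the standard interior regularity theory for the steady equations in
three dimensions.  For fixed $\nu$, fixed smooth $f$ and $0\le\alpha\le1$, a
bound for a solution in $H^1$ of a domain implies a bound in every $C^j$ on
compact subsets; see \cite[Chapters~IV and~X]{Galdi} and \cite{ST}.

\begin{proposition}\label{prop:limit}
For each $0<\nu\le1$ there is a smooth, symmetric, steady solution $u_\nu$ of
\eqref{eq:NS} with $u_\nu\in L^6$ and $\nabla u_\nu\in L^2$.  It satisfies
\eqref{eq:zeroth}, \eqref{eq:local-main} and \eqref{eq:tail}, as well as
\begin{equation}\label{eq:limit-bounds}
 \Dcal\le C,\qquad
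 \nu\bigl(\|\nabla\xi\|_{L^2}^2+\|\xi\|_{L^6}^2\bigr)\le C .
\end{equation}
The inequalities \eqref{eq:recursion} and \eqref{eq:averages} remain valid
for $u_\nu$, with $\alpha=0$ in \eqref{eq:Z}.
\end{proposition}

\begin{proof}
Let $u^\alpha$ be an admissible solution of (S).  By \eqref{eq:energy},
\eqref{eq:local} and Sobolev's inequality, $\nabla u^\alpha$ is bounded in
$L^2$ and $u^\alpha$ is bounded in $L^6$, uniformly in $\alpha$.  Along a
sequence $\alpha\to0$, therefore, $u^\alpha$ converges in
$C^\infty_{\rm loc}$ to a symmetric steady solution $u_\nu$ of
\eqref{eq:NS}.  The quantities $\psi$, $\xi$, $W$ and $\Lambda(R)$ converge as
well; note that $\ut/r$ converges locally uniformly away from the origin.
Fatou's lemma gives \eqref{eq:limit-bounds}.

The first bound in \eqref{eq:Ztail} is uniform in $\alpha$ and tends to zero
as $R\to\infty$.  Together with the local convergence, it shows that $Z(R)$
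converges to $\nu\iint_{\varrho>R}rw^2$ for every $R\ge0$.  This proves
\eqref{eq:tail} and allows us to pass to the limit in \eqref{eq:recursion}
and \eqref{eq:averages}.  The case $R=0$, with \eqref{eq:energy} and
\eqref{eq:divcurl}, gives $\varepsilon_\nu=W$.  The bounds in
\eqref{eq:zeroth} and \eqref{eq:local-main} now follow from
Propositions~\ref{prop:local} and~\ref{prop:work} and from
$W\le C\|u_\nu\|_{L^2(B_1)}$.
\end{proof}

From now on $u_\nu$ is this solution.  We prove its decay first, because
Lemma~\ref{lem:KH} requires finite energy.

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Fix $\nu$ and write $u=u_\nu$.  In this proof, constants may depend on $\nu$.

\smallskip
\noindent\emph{Step 1: $|u(x)|=o(|x|^{-1})$.}
Since $r\le\varrho/\gamma$ and $\Dcal<\infty$, dominated convergence gives
\[
 \tau(s):=\frac1s\iint_{\varrho<s}r\ut^2
 \le\iint\min\Bigl\{\frac\varrho s,1\Bigr\}\frac{\ut^2}\gamma\longrightarrow0
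 \qquad(s\to\infty).
\]
Along each ray, \eqref{eq:psi} gives
$\psi^2\le s\int_0^sr^2\ut^2\dd\varrho$ for $\varrho\le s$.  We integrate
this against
$\mathrm d\varrho\,\mathrm d\vartheta/\cos\vartheta=\mathrm dr\,\mathrm dz/r$
and obtain
\[
 \iint_{\varrho<s}\frac{\psi^2}r\le s^3\tau(s).
\]
Now use \eqref{eq:local-parts} with a cutoff that equals one on $[R/2,4R]$
and is supported in $(R/4,8R)$.  The Cauchy--Schwarz inequality gives
\[
 \frac1R\iint_{R/2<\varrho<4R}r|u|^2
 \le C\tau(8R)^{1/2}\bigl[X(R/4)^{1/2}+\tau(8R)^{1/2}\bigr].
\]
Since also $\Dcal_{[R/2,4R]}\to0$, we conclude that
\begin{equation}\label{eq:Lambda-small}
 \Lambda(R)\le o(1)\bigl[1+X(R/4)^{1/2}\bigr]\qquad(R\to\infty).
\end{equation}
The exponent of $\Lambda$ in \eqref{eq:recursion} is less than $2$.  Hence
\[
 X(3R)\le\tfrac12X(R/2)+o(1)\bigl[1+X(R/4)\bigr].
\]
The function $X$ is locally bounded, so this inequality shows first that $X$
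is bounded, and then that $\limsup X\le\frac12\limsup X$.  Thus $X(R)\to0$.
By \eqref{eq:Lambda-small} and \eqref{eq:averages}, $Y\to0$ as $R\to\infty$.
This means that the rescaled fields $Ru(R\,\cdot)$, which solve the unforced
equations in $\{1<|x|<3\}$, tend to zero in $H^1$ of this annulus.  By
interior regularity they tend to zero uniformly on $|x|=2$.

\smallskip
\noindent\emph{Step 2: Improvement of the rate.}
This step is a standard perturbation argument; compare \cite{ST,KS}.  Let
$\mathsf U$ be the fundamental tensor of the Stokes system with viscosity
$\nu$, so that $|\nabla^j\mathsf U(x)|\le C|x|^{-1-j}$.  Put
\[
 \mathcal B(v_1,v_2):=-\mathsf U*\nabla\cdot(v_1\otimes v_2),\qquad
 \|v\|_s:=\sup\jx^s|v(x)|,
\]
where the derivative is placed on $\mathsf U$.  For $0<s<2$ we have
$\int|x-y|^{-2}\langle y\rangle^{-1-s}\dd y\le C_s\jx^{-s}$, and hence
$\|\mathcal B(v_1,v_2)\|_s\le C_s\|v_1\|_1\|v_2\|_s$.  By Step~1,
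$\|u\|_1<\infty$.  The field $u-\mathsf U*f-\mathcal B(u,u)$ solves the
homogeneous Stokes system and tends to zero at infinity, so it vanishes.

Let $v=u\mathbf 1_{\{|x|>R\}}$.  Then
\[
 u=u_*+\mathcal B(v,u),\qquad u_*:=\mathsf U*f+\mathcal B(u-v,u).
\]
We have $\|u_*\|_2<\infty$, because $\int f\dd x=0$ by symmetry and $u-v$ has
compact support.  By Step~1, $\|v\|_1\to0$ as $R\to\infty$.  For large $R$,
the operator $\mathcal B(v,\cdot)$ is thus a contraction both for
$\|\cdot\|_1$ and for $\|\cdot\|_{7/4}$, and the Neumann series shows that
$\|u\|_{7/4}<\infty$.  Finally,
$\int|x-y|^{-2}\langle y\rangle^{-7/2}\dd y\le C\jx^{-2}$ gives
$\|u\|_2<\infty$.
\end{proof}

\subsection{From the location of the dissipation to the four-fifths law}

Let $\chi_R$ be a smooth cutoff at scale $R$ that equals one on $B_R$ and is
supported in $B_{2R}$.  We again write $u=u_\nu$.  By
Theorem~\ref{thm:decay}, $u\in H^1\cap L^\infty$, so Lemma~\ref{lem:KH}
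applies.  Since $K$ is even and $f$ is smooth, \eqref{eq:local-main} gives
\begin{equation}\label{eq:force-error}
 \left|\int(K_\ell*f)\cdot u\dd x-\varepsilon_\nu\right|
 \le C\ell^2\|u\|_{L^2(B_2)}\le C\ell^2\qquad(0<\ell\le1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
Estimate \eqref{eq:tail} is contained in Proposition~\ref{prop:limit}.  To
prove \eqref{eq:low}, write $u=\chi_Ru+(1-\chi_R)u$ with $R\ge1$.  By
Plancherel's theorem, \eqref{eq:divcurl}, \eqref{eq:local-main} and
\eqref{eq:tail}, the left side of \eqref{eq:low} is at most
\begin{align*}
 &C\nu\ell^{-2}\|\chi_Ru\|_{L^2}^2+C\nu\|\nabla[(1-\chi_R)u]\|_{L^2}^2\\
 &\qquad\le C\nu\ell^{-2}R[\log(2+R)]^2+C\nu^{-1/3}R^{-1}[\log(2+R)]^{10/3}.
\end{align*}
We choose $R=\ell\nu^{-2/3}L_\nu^{2/3}$.  For $\ell_\nu\le\ell\le1$ we have
$R\ge1$ and $\log(2+R)\le CL_\nu$.  Both terms are then at most
$C\nu^{1/3}L_\nu^{8/3}/\ell=C\ell_\nu/\ell$.

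To prove \eqref{eq:sharp}, we combine \eqref{eq:KH}, \eqref{eq:force-error}
and the second bound in \eqref{eq:Khat}.  Since
$|k||\widehat u|=|\widehat\Om|$, this gives
\begin{align*}
 \frac{|S_\nu(\ell)|}\ell
 &\le C\ell^2+C\nu\int\min\{1,\ell^2|k|^2\}|\widehat\Om|^2\dd k\\
 &\le C\ell^2+C\nu\ell^2\|\nabla(\chi_R\Om)\|_{L^2}^2
 +C\nu\|(1-\chi_R)\Om\|_{L^2}^2 .
\end{align*}
We have $\Om=\xi\,(x_2,-x_1,0)$.  Hence \eqref{eq:limit-bounds} and H\"older's
inequality give
\[
 \nu\|\nabla(\chi_R\Om)\|_{L^2}^2
 \le C\nu\bigl(R^2\|\nabla\xi\|_{L^2}^2+\|\xi\|_{L^2(B_{2R})}^2\bigr)\le CR^2 .
\]
Take $R=\nu^{-1/3}L_\nu^4$ and use \eqref{eq:tail}.  For
$\ell\le\nu^{1/3}L_\nu^{-5}$ we obtain
$|S_\nu(\ell)|/\ell\le C(L_\nu^{-2}+L_\nu^{-2/3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only \eqref{eq:45} remains.  By the first bound in \eqref{eq:Khat} and by
\eqref{eq:low},
\[
 \nu\left|\int\nabla u:(K_\ell*\nabla u)\dd x\right|
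 \le C\nu\int\min\{|k|^2,\ell^{-2}\}|\widehat u|^2\dd k\le\frac{C\ell_\nu}\ell .
\]
Inserting this and \eqref{eq:force-error} in \eqref{eq:KH}, we find
\[
 \left|\frac{5S_\nu(\ell)}{4\ell}+\varepsilon_\nu\right|
 \le C\Bigl(\ell^2+\frac{\ell_\nu}\ell\Bigr).
\]
Division by $\frac54\varepsilon_\nu\ge c$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rest}]
The local energy bound is part of Proposition~\ref{prop:local}.  The energy
identity
\begin{equation}\label{eq:energy-time}
 \frac12\|u(t)\|_{L^2}^2+\nu\int_0^t\|\nabla u\|_{L^2}^2\dd s=\int_0^tW\dd s
\end{equation}
and \eqref{eq:local} give the upper bound for the dissipation.  For the lower
bound, we must show that the injected energy is not merely stored.

The Cartesian components of $\Om$ are odd in $z$.  Hence, by the last
assertion of Proposition~\ref{prop:local},
\[
 |\widehat u(k,t)|=\frac{|\widehat\Om(k,t)|}{|k|}
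 \le\int_{\R^3}|z||\Om|\dd x=4\pi\iint rz\,w\le Ct .
\]
It follows that
$\|u(t)\|_{L^2}^2\le Ct^2\kappa^3+\kappa^{-2}\|\nabla u(t)\|_{L^2}^2$ for
every $\kappa>0$.  By the upper bound, there is $t\in[T/2,T]$ with
$\|\nabla u(t)\|_{L^2}^2\le C/\nu$.  Taking $\kappa=T^{-2/5}$ gives
$\|u(t)\|_{L^2}^2\le C_\nu T^{4/5}$.  Now \eqref{eq:energy-time} and
Proposition~\ref{prop:work}, applied at this time $t$, yield
\[
 \nu\int_0^T\|\nabla u\|_{L^2}^2\dd s\ge\tfrac12cT-C-C_\nu T^{4/5}.
\]
We divide by $T$ and let $T\to\infty$.
\end{proof}

\begin{remark}\label{rem:scales}
The exponent $1/3$ agrees with the following heuristic, which plays no role
in the proofs.  The force expels fluid along the plane $z=0$ with speed and
volume flux of order one.  At distance $r$ the resulting sheet has thickness
$1/r$, whereas viscosity acts over the width $(\nu r)^{1/2}$.  The two agree
at $r=\nu^{-1/3}$, where the thickness is $\nu^{1/3}$.  Beyond this radius one
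expects the laminar radial jet of Squire \cite{Squire}.  Steadiness enters the
proof in \eqref{eq:flux-identity}, where the energy flux is evaluated on a
single sphere.  We do not know whether \eqref{eq:45} holds for the long-time
averages in Theorem~\ref{thm:rest}.
\end{remark}

\appendix
\section{Construction of admissible solutions}\label{app:existence}

As in \cite{KNSS}, we regard \eqref{eq:xi} as an equation on
$\R^5=\R^4\times\R$, where it has no singularity on the axis.  The drift is
the field with radial component $u^r$ and axial component $u^z$.  In this
appendix, $\nu$ and $\alpha$ are fixed.

\begin{proof}[Proof of Lemma~\ref{lem:existence}]
\emph{Problem \textup{(S)}.}
Let $M=\alpha^{-1}(\|G\|_{L^\infty}+\iint g)$ and
$\Xi=A(B^2+\varrho^2)^{-5}$, where $A,B\ge1$ will be chosen below.  Let
$\mathcal K$ be the set of continuous functions $\xi(r,z)$ that are odd in
$z$ and satisfy
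\[
 0\le\xi\le\min\{M,\Xi\}\ \text{ on }\Pp,\qquad\iint r\xi\le M .
\]
This set is convex and closed for uniform convergence.

Let $u$ be the Biot--Savart velocity of $\xi\in\mathcal K$.  It is locally
H\"older continuous.  If $x,y\in\R^3$ have meridional coordinates
$P=(r,z)$ and $\bar P=(\bar r,\bar z)$, integration over the azimuthal angle
of $y$ gives
\[
 \int_0^{2\pi}\frac{\bar r\dd\theta}{|x-y|^2}
 =\frac{2\pi\bar r}{|P-\bar P|\,[(r+\bar r)^2+(z-\bar z)^2]^{1/2}}
 \le\frac{2\pi}{|P-\bar P|}.
\]
Splitting the Biot--Savart integral at $|P-\bar P|=(1+r)^{-1/2}$, we obtain
\[
 |u|\le CM(1+r)^{1/2},
\]
with a constant independent of $A$ and $B$.  Hence
\[
 |u||\nabla\Xi|+\nu|\Delta_5\Xi|\le C(MB^{-1/2}+B^{-2})\,\Xi .
\]
We choose first $B$ and then $A$ so large that, for all $\xi\in\mathcal K$,
\[
 (\alpha+u\cdot\nabla-\nu\Delta_5)\Xi\ge\tfrac12\alpha\,\Xi\ge|G| .
\]

Now solve $(\alpha+u\cdot\nabla-\nu\Delta_5)\tilde\xi=G$ on expanding balls of
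$\R^5$ with zero boundary values.  The barriers $\Xi$ and $M$ and interior
estimates give a solution on $\R^5$ with $|\tilde\xi|\le\min\{M,\Xi\}$.  By
the maximum principle it is the only solution that tends to zero at
infinity.  It is therefore a function of $(r,z)$ that is odd in $z$, and a
further application of the maximum principle shows that it is nonnegative on
$\Pp$.

The function $\tilde w=r\tilde\xi$ satisfies \eqref{eq:w} with the drift $u$.
Integrate this equation over $\Pp$ against $\chi_R$.  The viscous boundary
terms are
\[
 -2\nu\int_0^\infty\chi_R\,\tilde\xi(0,z)\dd z
 -\nu\int_0^\infty\chi_R\,\partial_z\tilde w(r,0)\dd r\le0,
\]
and the terms containing derivatives of $\chi_R$ tend to zero as
$R\to\infty$.  Thus $\alpha\iint r\tilde\xi\le\iint g$, and
$\tilde\xi\in\mathcal K$.

Interior estimates and the barrier $\Xi$ show that the map
$\xi\mapsto\tilde\xi$ has precompact image.  The velocity depends
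continuously on $\xi\in\mathcal K$, so uniqueness shows that the map is
continuous.  Schauder's theorem provides a fixed point.  With
$\varphi=(-\Delta_5)^{-1}\xi$ we have $u^r=r\varphi_z$ and
$u^z=-2\varphi-r\varphi_r$, so elliptic bootstrapping shows that $\xi$ and
$u$ are smooth.  The drift is uniformly H\"older continuous and bounded, and
interior Schauder estimates on unit balls give
$|\nabla^j\xi|\le C_{\alpha,\nu}\jx^{-10}$ for $j\le2$.  Finally,
$\alpha u+(u\cdot\nabla)u-\nu\Delta u-f$ is curl-free and hence a gradient.

\smallskip
\noindent\emph{Problem \textup{(E)}.}
Axisymmetric swirl-free solutions of \eqref{eq:NS} with smooth axisymmetric
swirl-free data and force are global and belong to $C([0,T];H^j)$ for all $j$
and $T$; see \cite{Lady,UY,LMNP}.  By uniqueness, the solution with $u(0)=0$
is symmetric.  On $[0,T]$, equation \eqref{eq:xi} is a linear parabolic
equation on $\R^5$ with bounded Lipschitz drift, and $\xi$ is bounded.  The
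maximum principle gives $\xi\ge0$ for $z>0$.  Comparison with
$Ae^{\lambda t}(1+\varrho^2)^{-5}$, for large $A$ and $\lambda$, gives the
decay of $\xi$.  Parabolic Schauder estimates give the decay of its first two
derivatives.
\end{proof}

\end{document}
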